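# Global well-posedness of the two-dimensional stochastic wave equation with defocusing nonlinearity of any odd degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Wick-ordered wave equation driven by additive space-time white noise on a closed surface is globally well-posed for every defocusing polynomial nonlinearity of odd degree $k$, with or without damping. Each deterministic datum in $H^s\times H^{s-1}$, $s>1-\frac1{k-1}$, almost surely gives a global solution of at most polynomial growth. For $k\ge5$ this answers a question of Gubinelli, Koch, Oh and Tolomeo. For $k=3$ it lowers their threshold from $4/5$ to $1/2$ and replaces their double exponential bound by a polynomial one. Global existence on $\mathbb R^2$ follows.

## 1. Introduction

Let $\mathcal M$ be a smooth closed connected Riemannian surface, for example $\mathbb T^2$. Fix $m>0$, $\kappa\ge0$, and a real polynomial $f$ of odd degree $k\ge3$ with leading coefficient $f_k>0$. Put
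$$L=m^2-\Delta,\qquad \Box=(\partial_t+\kappa)^2+L,\qquad \vec u=(u,(\partial_t+\kappa)u),\qquad \mathcal H^s=H^s\times H^{s-1}.$$
With $\xi$ a space-time white noise, we study
$$\Box u\,+:\!f(u)\!:\;=\xi,\qquad \vec u(0)=\vec u_0\in\mathcal H^s. \tag{1}$$
The main case is the undamped equation, $\kappa=0$, for which no invariant Gibbs measure is available. The choice $\kappa=\frac12$, $m^2=\frac34$ gives the usual damped operator $\partial_t^2+\partial_t+1-\Delta$.

Let $\Psi$ solve $\Box\Psi=\xi$ with zero data. As in [DPD, GKO], a solution of (1) means $u=\Psi+v$, where $v$ is a mild solution of
$$\Box v+\mathcal N(v)=0,\qquad \vec v(0)=\vec u_0,\qquad \mathcal N(v)=\sum_{j=0}^k\frac1{j!}:\!f^{(j)}(\Psi)\!:v^j. \tag{2}$$

### Previous results

Gubinelli, Koch and Oh [GKO] proved local well-posedness on $\mathbb T^2$ for all powers. Oh, Robert and Tzvetkov [ORT] extended this to closed surfaces.

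Gubinelli, Koch, Oh and Tolomeo [GKOT, Theorem 1.2] proved global well-posedness on $\mathbb T^2$ for $k=3$ and $s>4/5$, with a double exponential growth bound. Tolomeo [To1] proved global well-posedness of the massless cubic equation on $\mathbb R^2$, also for $s>4/5$.

For $k\ge5$, global solutions were constructed for the *damped* equation with *Gibbs-distributed* data [GKOT, ORT, OTWZ]. The undamped problem is left open in [GKOT, Remark 1.5(iv)]:

> "At this point, we do not know how to prove global well-posedness of the renormalized (undamped) SNLW with (super-)quintic nonlinearity."

Remark 1.3(ii) of that paper also raises the problem of improving the double exponential bound. To my knowledge both problems have remained open.

### New results

**Theorem 1.** *Let $k\ge3$ be odd and $1-\frac1{k-1}<s<1$. There is $\beta=\beta(k,s)$ with the following property. For every $\vec u_0\in\mathcal H^s(\mathcal M)$, almost surely, (2) has a unique global solution $\vec v\in C([0,\infty);\mathcal H^s)$, and*
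$$\sup_{t\ge0}\,(1+t)^{-k\beta}\|\vec v(t)\|_{\mathcal H^s}<\infty .$$

**Corollary 2.** *For the same $k,s,m,\kappa$ and every $\vec u_0\in\mathcal H^s_{\rm loc}(\mathbb R^2)$, almost surely, (2) has a unique solution $\vec v\in C([0,\infty);\mathcal H^s_{\rm loc}(\mathbb R^2))$.*

Smoother data, including all finite-energy data, are covered by inclusion. The statement has the same form as that of [GKOT, Theorem 1.2]. Their cubic proof is pathwise, however, whereas ours is probabilistic: our null set may depend on $\vec u_0$.

### Method

As Robert and Zine [RZ] do for the stochastic Ginzburg–Landau equation on surfaces, we Wick-order with the exact variance $\sigma_N(t,x)$ and control Wick powers through the logarithmic singularity of the Green function. Following [MW], they then absorb every rough term into the defocusing potential and the gradient term, by duality and interpolation [RZ, Lemma 4.6]. This absorption works in every degree.

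The wave equation has no dissipation into which to absorb these terms. We instead apply a similar absorption to a free energy, as is done for static measures in [BG]. Two further steps connect this to the dynamics.

1. The noise heats the field to a temperature $a(t)^2$. After the substitution $u=aw$, equation (1) becomes exactly a Langevin equation at unit temperature with a time-dependent potential. Free-energy bounds then give Gaussian tails for solutions started from a suitable Gibbs law (Section 3).
2. The solution with deterministic data is compared with such a solution. Discrepancies below a frequency $K$ are moved into the noise, and those above $K$ are perturbative. The Gaussian tails beat the resulting Girsanov cost (Section 4).

The first step is in the spirit of Bourgain's invariant measure argument [B1], Jarzynski's identity [J], and the evolving white-noise measures for stochastic KdV in [OQS]. The second draws on the Girsanov couplings of [FT, To2] and on Bourgain's high–low decomposition [B2].

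## 2. Preliminaries

Let $(\varphi_n)$ be a real orthonormal basis with $L\varphi_n=\omega_n^2\varphi_n$ and $\omega_n\ge m$. Let $\Pi_N$ be the orthogonal projection onto $E_N=\operatorname{span}\{\varphi_n:\omega_n\le N\}$, and let $\Pi_N^\perp=I-\Pi_N$. We use the norms $\|g\|_{W^{b,q}}=\|L^{b/2}g\|_{L^q}$, with $H^b=W^{b,2}$. Fix
$$\alpha=1-s<\tfrac12,\qquad \delta=1-(k-1)\alpha>0,\qquad \varepsilon=\min\Big\{\alpha,\frac{\delta}{2k+2},\frac2{(k+1)^2}\Big\},$$
and set $r=2/\varepsilon$ and $\mathcal Y=W^{-\varepsilon,r}$. A prime on an exponent denotes its Hölder conjugate.

Constants $C,c>0$ may depend on $\mathcal M,m,\kappa,f,s,\vec u_0$ and on the time $t_0$ introduced below. They do not depend on $N$, $K$ or $T$.

The *mode coordinates* of a pair $(y_1,y_2)$ are $(\omega_n\langle y_1,\varphi_n\rangle,\langle y_2,\varphi_n\rangle)\in\mathbb R^2$. In these coordinates the propagator $S(t)$ of $\Box$ is $e^{-\kappa t}$ times a rotation. Hence
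$$\|\vec y(t)\|_{\mathcal H^s}\le\|\vec y(t')\|_{\mathcal H^s}+\int_{t'}^t\|\Box y\|_{H^{-\alpha}}\,d\tau\qquad(t'\le t). \tag{3}$$

Define Hermite polynomials by $e^{\lambda y-\sigma\lambda^2/2}=\sum_jH_j(y;\sigma)\lambda^j/j!$. For a polynomial $P$, let $P(y;\sigma)$ be obtained by replacing each $y^j$ with $H_j(y;\sigma)$. The generating function gives
$$P(y+z;\sigma)=\sum_j\frac{1}{j!}P^{(j)}(y;\sigma)z^j, \tag{4}$$
$$H_j(ay;a^2\sigma+\rho)=\sum_{2i\le j}\frac{j!}{i!\,(j-2i)!}\Big(-\frac\rho2\Big)^ia^{j-2i}H_{j-2i}(y;\sigma). \tag{5}$$

Besides Sobolev embedding and interpolation, we use three standard facts.

* **(F1)** The kernels $G$ of $L^{-1}$ and $G_\varepsilon$ of $L^{-\varepsilon/2}$ satisfy $0\le G\le C(1+|\log d|)$ and $0\le G_\varepsilon\le Cd^{\,\varepsilon-2}$, where $d$ is the distance. These follow from Gaussian heat kernel bounds; compare [RZ, Lemma 2.9].
* **(F2)** Uniformly in $x$ and $\lambda\ge0$, we have $\sum_{\lambda\le\omega_n<\lambda+1}\varphi_n(x)^2\le C(1+\lambda)$ [H].
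* **(F3)** The fractional Leibniz rule gives $\|g_1\cdots g_n\|_{W^{\varepsilon,q}}\le C\prod_i\|g_i\|_{W^{\varepsilon,q_i}}$ when $1<q,q_i<\infty$ and $\sum_i1/q_i\le1/q$.

### Products

For $K\ge1$ put
$$[g]_K=\|\Pi_Kg\|_{L^2}+K^\alpha\|\Pi_K^\perp g\|_{H^{-\alpha}}.$$

**Lemma 3.** *(a) For $0\le j\le k$,*
$$\|Yv_1\cdots v_j\|_{H^{-\alpha}}\le C\|Y\|_{\mathcal Y}\prod_i\|v_i\|_{H^s}.$$

*(b) If $1\le j\le k$ and $\Pi_Kz=0$, then*
$$[Yz^j]_K\le CK^{j\alpha-1+(k+2)\varepsilon}\|Y\|_{\mathcal Y}\|z\|_{H^s}^j .$$

*Proof.* Suppose $b,b_0\in[\varepsilon,1)$ satisfy
$$j(1-b)+(1-b_0)\le2-(k+2)\varepsilon. \tag{6}$$
We have $H^b\subset W^{\varepsilon,q}$ with $2/q=1-b+\varepsilon$, and likewise $H^{b_0}\subset W^{\varepsilon,q_0}$. By (6), $j/q+1/q_0\le1-\varepsilon/2=1/r'$. Thus (F3) and duality give
$$\|Yv_1\cdots v_j\|_{H^{-b_0}}\le C\|Y\|_{\mathcal Y}\prod_i\|v_i\|_{H^b}.$$
At $(b,b_0)=(s,\alpha)$ the left side of (6) is at most $2-\delta$. This proves (a).

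For $j\ge1$, the left side of (6) is at least $2-2\varepsilon$ at $(\varepsilon,\varepsilon)$. So equality holds in (6) for some $b\in[\varepsilon,s]$ and $b_0\in[\varepsilon,\alpha]$. For this pair,
$$\|z\|_{H^b}\le K^{b-s}\|z\|_{H^s},\qquad [g]_K\le2K^{b_0}\|g\|_{H^{-b_0}},$$
and $j(b-s)+b_0=j\alpha-1+(k+2)\varepsilon$. This proves (b). ∎

### Wick powers

**Lemma 4.** *Let $\Phi\in E_N$ have independent centred Gaussian coefficients with variances at most $B\omega_n^{-2}$. For deterministic $b\in L^{4r}$, $0\le j\le k+1$ and $q\ge2$,*
$$\big\|\,b\,H_j(\Phi;\mathbb E\Phi^2)\big\|_{L^q(\Omega;\mathcal Y)}\le C(Bq)^{j/2}\|b\|_{L^{4r}} .$$

*Proof.* Let $\mathcal C$ be the covariance kernel of $\Phi$. Let $G^{(N)}$ be the kernel of
$$e^{-L/N^2}L^{-1}=\int_{N^{-2}}^\infty e^{-tL}\,dt.$$
Then $0\le G^{(N)}\le G$ pointwise, and $3BG^{(N)}-\mathcal C$ is positive semidefinite. By the Schur product theorem, so is $(3BG^{(N)})^j-\mathcal C^j$. With $\phi_x=bG_\varepsilon(x,\cdot)$, we get
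$$\mathbb E\big|L^{-\varepsilon/2}(bH_j)(x)\big|^2=j!\iint\mathcal C^j\,\phi_x\otimes\phi_x\le CB^j\|G^j\|_{L^{4r}(\mathcal M^2)}\|\phi_x\|_{L^{(4r)'}}^2 .$$
By (F1), $G^j\in L^{4r}$ and $G_\varepsilon(x,\cdot)$ is bounded in $L^{(2r)'}$. So the right side is at most $CB^j\|b\|_{L^{4r}}^2$. Gaussian hypercontractivity and Minkowski's inequality give the claim for $q\ge r$. Smaller $q$ follow by Hölder's inequality. ∎

Put $\Psi_N=\Pi_N\Psi$, $\sigma_N(t,x)=\mathbb E\Psi_N(t,x)^2$, and $:\!\Psi_N^j\!:\;=H_j(\Psi_N;\sigma_N)$. Lemma 4 applies to $\Psi_N(t)$ with $B=t$. The sequence $(:\!\Psi_N^j\!:)_{N\in\mathbb N}$ is therefore an $L^2$-bounded martingale in the reflexive space $L^2(0,T;\mathcal Y)$. It converges there almost surely, for every $T$, and its limit defines $:\!\Psi^j\!:$.

These are the usual Wick powers. Indeed, $:\!\Psi^j\!:$ tested against a smooth function is a $j$-fold Wiener integral. Regularizing $\Psi$ by a self-adjoint smoothing operator $P$ commuting with $L$ applies $P^{\otimes j}$ to the kernel of that integral. So smooth spectral cutoffs, or even mollifiers on a torus, give the same limit.

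### Local theory

We use the Galerkin equation on $E_N$,
$$\Box u+\Pi_Nf(u;\sigma_N)=\Pi_N\xi. \tag{7}$$
Let $F'=f$. For fixed $N$ and on bounded time intervals, the function $\frac12\|\vec u\|_{\mathcal H^1}^2+\int F(u;\sigma_N)$ plus a large constant dominates $1+\|\vec u\|^2+\|u\|^{k+1}$, and hence its own Itô drift, up to a constant factor. So (7) has a unique global strong solution from any initial time and state.

Let $u_N$ be the solution with $\vec u_N(0)=\Pi_N\vec u_0$. Set
$$v_N=u_N-\Psi_N,\qquad \mathcal N_N=\Pi_Nf(u_N;\sigma_N)=-\Box v_N .$$

**Lemma 5.** *Almost surely, (2) has a unique maximal solution $\vec v\in C([0,T^*);\mathcal H^s)$ with $T^*>0$, and $\vec v$ is unbounded if $T^*<\infty$. For every $T<T^*$,*
$$\vec v_N\to\vec v\ \text{ in }C([0,T];\mathcal H^s),\qquad \mathcal N_N\to\mathcal N(v)\ \text{ in }L^2(0,T;H^{-\alpha}).$$

*Proof.* By Lemma 3(a), $\mathcal N:H^s\to H^{-\alpha}$ is bounded and Lipschitz on balls, with constants in $L^2_{\rm loc}(dt)$. With (3), the contraction principle gives existence, uniqueness and the blow-up alternative.

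By (4), $v_N$ solves (2) with data $\Pi_N\vec u_0$ and with the nonlinearity
$$y\mapsto\Pi_N\sum_j\tfrac1{j!}:\!f^{(j)}(\Psi_N)\!:y^j.$$
The Lipschitz constants of these maps on balls are bounded in $L^2(0,T)$, uniformly in $N$. Their values at $y=v$ converge to $\mathcal N(v)$ in $L^2(0,T;H^{-\alpha})$. Gronwall's inequality, applied up to the first time that $\|\vec v_N-\vec v\|_{\mathcal H^s}=1$, gives both convergences. ∎

## 3. Solutions started from a Gibbs law

### The free energy

Let $\mu$ be the Gaussian probability measure on $E_N^2$ with density proportional to $\exp(-\frac12\|(w,\dot w)\|_{\mathcal H^1}^2)$. It is standard in mode coordinates. Put
$$c_N(x)=\int w(x)^2d\mu=\sum_{\omega_n\le N}\frac{\varphi_n(x)^2}{\omega_n^2},\qquad \Lambda(V)=\log\int e^{-V(w)}d\mu .$$
The next lemma uses an absorption argument similar to that of [RZ].

**Lemma 6.** *Let $V(w)=\sum_{j=0}^{k+1}\int b_jH_j(w;c_N)\,dx$, where $b_{k+1}=\lambda$ is a positive constant. Then*
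$$\Lambda(V)\le C(1+\lambda^{-1})^r\Big(1+\sum_{j=0}^{k+1}\|b_j\|_{L^{4r}}\Big)^r .$$

*Proof.* The polynomial $V$ is bounded below on $E_N$. The probability measure $\nu=e^{-V-\Lambda(V)}\mu$ has relative entropy
$$\operatorname{Ent}(\nu|\mu)=-\Lambda(V)-\int V\,d\nu.$$
Talagrand's inequality [Ta] states that $W_2(\nu,\mu)^2\le2\operatorname{Ent}(\nu|\mu)$ for a standard Gaussian $\mu$ in any dimension. So there is a coupling $(\Phi,\Phi+\Theta)$ of the $w$-marginals of $\mu$ and $\nu$ with
$$-\Lambda(V)\ge\mathbb E\Big[V(\Phi+\Theta)+\tfrac12\|\Theta\|_{H^1}^2\Big].$$
By (4),
$$V(\Phi+\Theta)=\lambda\int\Theta^{k+1}+\sum_{l=0}^k\langle Y_l,\Theta^l\rangle,\qquad Y_l=\sum_{j\ge l}\binom jl b_jH_{j-l}(\Phi;c_N).$$

Let $\mathcal E=1+\|\Theta\|_{H^1}^2+\|\Theta\|_{L^{k+1}}^{k+1}$ and $\frac1q=\frac\varepsilon2+\frac{1-\varepsilon}{k+1}$. Interpolation gives
$$\|\Theta\|_{W^{\varepsilon,q}}\le C\|\Theta\|_{H^1}^\varepsilon\|\Theta\|_{L^{k+1}}^{1-\varepsilon}\le C\mathcal E^{1/q}.$$
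Since $\varepsilon\le2/(k+1)^2$, we have $k/q\le1/r'$. Hence (F3) gives $\|\Theta^l\|_{W^{\varepsilon,r'}}\le C\mathcal E^{1/r'}$ for $l\le k$. With $\eta=\min(\lambda,\frac12)$, Young's inequality yields
$$\sum_l|\langle Y_l,\Theta^l\rangle|\le\eta\,\mathcal E+C\eta^{1-r}\sum_l\|Y_l\|_{\mathcal Y}^r .$$
Thus $\Lambda(V)\le\eta+C\eta^{1-r}\sum_l\mathbb E\|Y_l\|_{\mathcal Y}^r$, and Lemma 4 concludes the proof. ∎

### Rescaling by the temperature

For $t>0$ define $a>0$ and $\Gamma$ by
$$a(t)^2=\frac12\int_0^te^{-2\kappa\tau}d\tau,\qquad \Gamma=\frac1{2a^2}.$$
In the undamped case, $a^2=t/2$ and $\Gamma=1/t$. In general,
$$(\partial_t+\kappa)a=\frac1{4a},\qquad a\le\sqrt t,\qquad 0\le\frac{t\dot a}{a}\le\frac12, \tag{8}$$
where the last bound holds because $a^2$ is concave.

Write $u=aw$ and $(w,\dot w)=D_t\vec u$, so that $D_t(y_1,y_2)=a^{-1}(y_1,\,y_2-\frac\Gamma2y_1)$. By (8),
$$(\partial_t+\kappa)^2(aw)=a\big(\ddot w+\Gamma\dot w+(\kappa\Gamma-\tfrac14\Gamma^2)w\big).$$
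Since $1/a=\sqrt{2\Gamma}$, equation (7) is equivalent to
$$\ddot w+\Gamma\dot w+Lw+\nabla V_t(w)=\sqrt{2\Gamma}\,\Pi_N\xi. \tag{9}$$
Here $\nabla$ is the $L^2$ gradient on $E_N$, and
$$V_t(w)=\int\Big(a^{-2}F(aw;\sigma_N(t))+\tfrac12(\kappa\Gamma-\tfrac14\Gamma^2)H_2(w;c_N)\Big)dx. \tag{10}$$

**Lemma 7.** *The function $\rho_N=\sigma_N-a^2c_N$ satisfies $|\rho_N|\le C$. For all $t'\ge0$,*
$$\|\partial_t\rho_N\|_{L^{4r}([t',t'+1]\times\mathcal M)}\le C.$$

*Proof.* By Itô's isometry,
$$\rho_N(t,x)=-\sum_{\omega_n\le N}\frac{\varphi_n(x)^2}{2\omega_n^2}\int_0^te^{-2\kappa\tau}\cos(2\omega_n\tau)\,d\tau .$$
The integral is at most $1/\omega_n$ in absolute value, so (F2) gives the first bound.

Next, $|\partial_t\rho_N(t,x)|\le|\psi_x(t)|$, where $\psi_x(t)=\sum_{\omega_n\le N}\omega_n^{-2}\varphi_n(x)^2e^{2i\omega_nt}$. By (F2), the Fourier transform of $e^{-(t-t')^2}\psi_x(t)$ at frequency $\lambda$ is bounded by
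$$C\sum_n\omega_n^{-2}\varphi_n(x)^2e^{-(\lambda-2\omega_n)^2/4}\le\frac C{1+|\lambda|}.$$
This function lies in $L^{(4r)'}(\mathbb R)$. Apply the Hausdorff–Young inequality and integrate in $x$. ∎

### Transport of the Gibbs law

Fix $t_0\in(0,1]$ and let $T\ge2$. Let $\mathbf Q$ be the finite measure on solutions $U$ of (7) on $[t_0,T]$ obtained by giving $D_{t_0}\vec U(t_0)$ the unnormalized distribution $e^{-V_{t_0}}\mu$, independently of the later noise. Put
$$\theta(t)=(t_0/t)^{k-1}.$$

**Proposition 8.** *There is $\beta_0=\beta_0(k,s)>0$ such that, for all $t\in[t_0,T]$ and all continuous $g\ge0$ on $E_N^2$,*
$$\int g(D_t\vec U(t))\,d\mathbf Q\le e^{CT^{\beta_0}}\|g\|_{L^{2/\theta(t)}(\mu)} .$$

*Proof.* Define
$$\widetilde V_t=V_t-\frac t{k-1}\partial_tV_t,\qquad\text{so that}\qquad\partial_t(\theta V_t)=-|\dot\theta|\,\widetilde V_t .$$

*Free-energy bounds.* By (5), $V_t$ has the form required in Lemma 6. Its coefficients $b_j$ are polynomials in $a,a^{-1},\rho_N$ that do not depend on $N$, with degrees bounded in terms of $k$. Its top coefficient is $\lambda_t=f_ka^{k-1}/(k+1)\ge c$.

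By (8), $\widetilde V_t$ has the same form, except that its coefficients also depend affinely on $\partial_t\rho_N$. Its top coefficient is
$$\lambda_t(1-t\dot a/a)\ge\lambda_t/2,$$
so $\widetilde V_t$ is still defocusing. Lemma 6 gives
$$\Lambda(\widetilde V_t)\le CT^{\beta_0-1}\big(1+\|\partial_t\rho_N(t)\|_{L^{4r}}\big)^r,\qquad \Lambda(2V_t)\le CT^{\beta_0},$$
for some $\beta_0(k,s)\ge1$. With Lemma 7, we obtain
$$\int_{t_0}^t|\dot\theta|\,\Lambda(\widetilde V_\tau)\,d\tau+\frac{\theta(t)}2\Lambda(2V_t)\le CT^{\beta_0}. \tag{11}$$

*Frozen coefficients.* By monotone convergence we may assume that $g$ is bounded. Take a partition $t_0<t_1<\dots<t_n=t$. On $[t_i,t_{i+1}]$, freeze $\Gamma$ and $V$ in (9) at their values at $t_i$, and let $P_i$ be the resulting Markov operator. Write $V_i=V_{t_i}$ and $\theta_i=\theta(t_i)$.

The frozen equation is the classical Langevin equation, which preserves $e^{-V_i}\mu$. Hence $P_i$ is a contraction on $L^{1/\theta_i}(e^{-V_i}\mu)$. Put
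$$g_n=g,\qquad g_i=P_ig_{i+1},\qquad I_i=\|g_ie^{-\theta_iV_i}\|_{L^{1/\theta_i}(\mu)} .$$
Contractivity and Hölder's inequality give
$$I_i\le\|g_{i+1}e^{-\theta_iV_i}\|_{L^{1/\theta_i}(\mu)}\le I_{i+1}\big\|e^{\theta_{i+1}V_{i+1}-\theta_iV_i}\big\|_{L^{1/(\theta_i-\theta_{i+1})}(\mu)} .$$
Since $\Lambda$ is convex, the logarithm of the last factor satisfies
$$(\theta_i-\theta_{i+1})\,\Lambda\Big(\frac1{\theta_i-\theta_{i+1}}\int_{t_i}^{t_{i+1}}|\dot\theta|\widetilde V_\tau\,d\tau\Big)\le\int_{t_i}^{t_{i+1}}|\dot\theta|\,\Lambda(\widetilde V_\tau)\,d\tau .$$
By Cauchy–Schwarz, $I_n\le e^{\theta(t)\Lambda(2V_t)/2}\|g\|_{L^{2/\theta(t)}(\mu)}$. As $\theta_0=1$, iteration and (11) give
$$\int(P_0\cdots P_{n-1}g)\,e^{-V_{t_0}}d\mu=I_0\le e^{CT^{\beta_0}}\|g\|_{L^{2/\theta(t)}(\mu)} .$$

*Removing the freezing.* Let the mesh tend to zero with $N$ fixed. The integrated noise terms converge uniformly along each path, by summation by parts. After subtracting them from $\dot w$, we have ordinary differential equations whose vector fields converge locally uniformly, with uniform local Lipschitz bounds. The limiting solution is global, so the frozen solutions converge to it. Dominated convergence finishes the proof. ∎

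We measure the size of a solution by
$$R_t(u)=1+\sum_{j=1}^k\|H_j(u;\sigma_N(t))\|_{\mathcal Y}^{1/j},\qquad \mathcal R(U)=\|R_t(U(t))\|_{L^{2k}(t_0,T)} .$$

**Corollary 9.** *For all $A>0$,*
$$\mathbf Q(\mathcal R>A)\le\exp\big(CT^{\beta_0}-cA^2T^{-k-1}\big).$$

*Proof.* By (5) and Lemmas 4 and 7, $\|R_t(aw)\|_{L^q(\mu)}\le C(Tq)^{1/2}$ for $q\ge2$. Apply Proposition 8 to $g=R_t(aw)^q$, using $1/\theta(t)\le CT^{k-1}$. For $q\ge2k$, Minkowski's inequality then gives
$$\int\mathcal R^q\,d\mathbf Q\le e^{CT^{\beta_0}}(C_1T^{k+1}q)^{q/2}.$$
Use Markov's inequality with $q=A^2/(eC_1T^{k+1})$. If this number is less than $2k$, use instead that $\mathbf Q$ has mass at most $e^{CT^{\beta_0}}$. ∎

## 4. Deterministic initial data

We use Girsanov's theorem in the following form. Let $W$ be the $E_N$-valued Brownian motion with $\dot W=\Pi_N\xi$. Let $h$ be progressively measurable and $E_N$-valued, with $\int\|h\|_{L^2}^2dt\le B$ almost surely. Then $W+\int_0^\cdot h$ is a Brownian motion under
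$$d\widetilde{\mathbb P}=\mathcal D\,d\mathbb P,\qquad \mathcal D=\exp\Big(-\int\langle h,dW\rangle-\frac12\int\|h\|_{L^2}^2dt\Big).$$
Since $\mathbb E\mathcal D^{-1}\le e^B$, Cauchy–Schwarz gives
$$(\mathbb EY)^2\le e^B\,\widetilde{\mathbb E}Y\qquad\text{for every random variable }0\le Y\le1. \tag{12}$$

Set
$$\beta=\max\Big\{\frac{\beta_0}{2\alpha},\frac{k+1}\varepsilon\Big\},\qquad K=T^\beta,\qquad A=K^{\alpha+\varepsilon}.$$
Then $T^{\beta_0}\le K^{2\alpha}$ and $T^{k+1}\le K^\varepsilon$. So Corollary 9 gives
$$\mathbf Q(\mathcal R>A)\le\exp\big(CK^{2\alpha}-cK^{2\alpha+\varepsilon}\big). \tag{13}$$
Each change of measure below will cost only $e^{CK^{2\alpha}}$.

Let
$$\Omega_N=\{\|\mathcal N_N\|_{L^2(0,t_0;H^{-\alpha})}<1\}.$$
On $\Omega_N$, (3) gives $\sup_{t\le t_0}\|\vec v_N(t)\|_{\mathcal H^s}\le C$.

**Proposition 10.** *There are $C$ and $T_1$ such that, for $T\ge T_1$ and $N\ge K$,*
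$$\mathbb P\Big(\Omega_N\cap\Big\{\sup_{t\le T}\|\vec v_N(t)\|_{\mathcal H^s}>K^k\Big\}\Big)\le CK^{-2\alpha}.$$

*Proof.* Write $D=D_{t_0}$.

**Step 1: correcting the Gaussian covariance.** The modes of $\vec\Psi_N(t_0)$ are independent. The $n$-th has the positive definite covariance
$$\int_0^{t_0}e^{-2\kappa\tau}\begin{pmatrix}\sin\omega_n\tau\\ \cos\omega_n\tau\end{pmatrix}\begin{pmatrix}\sin\omega_n\tau\\ \cos\omega_n\tau\end{pmatrix}^{\!\top}d\tau=a(t_0)^2I+O(\omega_n^{-1}).$$
On this mode $D$ is invertible and equals $a(t_0)^{-1}I+O(\omega_n^{-1})$. So the $n$-th mode of $D\vec\Psi_N(t_0)$ has a positive definite covariance
$$\Sigma_n=I+O(\omega_n^{-1}).$$
In particular, all eigenvalues of all the $\Sigma_n$ lie in $[\gamma,1/\gamma]$ for some $\gamma\in(0,1)$.

Define a linear map $J$ on $E_N^2$ by letting $DJD^{-1}$ act as $I$ on the modes with $\omega_n\le K$, and as $\Sigma_n^{-1/2}$ on the others. Then $\Pi_K(I-J)=(I-J)\Pi_K=0$. By (F2),
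$$\mathbb E\|(I-J)\vec\Psi_N(t_0)\|_{\mathcal H^s}^2\le C\sum_{\omega_n>K}\omega_n^{-2\alpha-2}\le CK^{-2\alpha}. \tag{14}$$

Let $\ell$ be the density of the law of $DJ\vec\Psi_N(t_0)$ with respect to $\mu$. Gaussian integration gives
$$\int\ell^{1+\gamma}d\mu=\prod_\lambda\lambda^{-\gamma/2}(1+\gamma-\gamma\lambda)^{-1/2},$$
where $\lambda$ runs over the eigenvalues of the $\Sigma_n$ with $\omega_n\le K$. The logarithm of each factor is $O((\lambda-1)^2)$. So the product is at most $\exp(C\sum_{\omega_n\le K}\omega_n^{-2})\le K^C$. By Hölder's inequality, for Borel $g:E_N^2\to[0,1]$,
$$\mathbb E\,g(DJ\vec\Psi_N(t_0))\le K^C\Big(\int g\,d\mu\Big)^{\gamma/(1+\gamma)}. \tag{15}$$

**Step 2: decomposing the state at time $t_0$.** Let $\vec y(t)=S(t)\Pi_K\vec u_0$. Let $\chi(t)$ be smooth, equal to $0$ near $0$ and to $1$ near $t_0$. Let $\tau_0$ be the first time at which $\int_0^t\|\mathcal N_N\|_{H^{-\alpha}}^2=1$. On $[0,t_0]$ put
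$$h_1=\Box(\chi y)-\mathbf 1_{t\le\tau_0}\Pi_K\mathcal N_N .$$
Since $\Box(\chi y)=\ddot\chi y+2\dot\chi(\partial_t+\kappa)y$, we have $\int_0^{t_0}\|h_1\|_{L^2}^2\le CK^{2\alpha}$. Define
$$X=J\Big(\vec\Psi_N(t_0)+\int_0^{t_0}S(t_0-t)(0,h_1(t))\,dt\Big).$$
Under the Girsanov measure for $h_1$, the variable $X$ has the law that $J\vec\Psi_N(t_0)$ has under $\mathbb P$.

On $\Omega_N$, Duhamel's formula shows that the integral equals $\Pi_K\vec v_N(t_0)$. So on $\Omega_N$,
$$X=J\vec\Psi_N(t_0)+\Pi_K\vec v_N(t_0),$$
$$\zeta:=\vec u_N(t_0)-X=(I-J)\vec\Psi_N(t_0)+\Pi_K^\perp\vec v_N(t_0).$$

Let $\Omega'\subset\Omega_N$ be the event on which, in addition,
$$\|(I-J)\vec\Psi_N(t_0)\|_{\mathcal H^s}\le1,\qquad \max_{1\le j\le k+1}\|:\!\Psi_N^j\!:(t_0)\|_{\mathcal Y}\le K^\alpha .$$
It belongs to $\mathcal F_{t_0}$, where $(\mathcal F_t)$ is the filtration of the noise. By (14), Lemma 4 and Chebyshev's inequality,
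$$\mathbb P(\Omega_N\setminus\Omega')\le CK^{-2\alpha}. \tag{16}$$
Regard $V_{t_0}$ as a function on $E_N^2$ through the first component. On $\Omega'$ we have
$$\Pi_K\zeta=0,\qquad\|\zeta\|_{\mathcal H^s}\le C,\qquad V_{t_0}(DX)\le C_2K^\alpha. \tag{17}$$

The first two claims are immediate. For the third, the first component of $X$ is $X_1=\Psi_N(t_0)+v'$ with $\|v'\|_{H^s}\le C$. By (10) and $|\rho_N|\le C$,
$$V_{t_0}(DX)=\int P(X_1;\sigma_N(t_0))\,dx+O(1)$$
for a fixed polynomial $P$ of degree $k+1$. Expand by (4) and apply Lemma 3(a). In the term $(v')^{k+1}$, pair one factor with the others using $H^s\subset H^\alpha$.

Now let $g:E_N^2\to[0,1]$ be Borel, and put $g'=g\,\mathbf 1_{\{V_{t_0}\le C_2K^\alpha\}}$. Then
$$\mathbf 1_{\Omega'}g(DX)\le g'(DX),\qquad \int g'\,d\mu\le e^{C_2K^\alpha}\int ge^{-V_{t_0}}d\mu.$$
Applying (12) with $h_1$, and then (15), to $g'$ gives
$$\mathbb E[\mathbf 1_{\Omega'}\,g(DX)]\le e^{CK^{2\alpha}}\Big(\int g\,e^{-V_{t_0}}d\mu\Big)^{c}. \tag{18}$$

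**Step 3: comparison after time $t_0$.** On $\Omega'$, let $z$ solve the following ordinary differential equation in $E_N$, whose coefficients are adapted:
$$\Box z=-\Pi_K^\perp Z,\qquad\vec z(t_0)=\zeta,\qquad Z=\Pi_N\big(f(u_N;\sigma_N)-f(u_N-z;\sigma_N)\big).$$
Stop at the first time $\tau$ at which
$$\int_{t_0}^\tau[Z]_K^2\,dt=K^{2\alpha}/T,$$
or at $\tau=T$ if that comes first. Up to this time, (3), (17) and Cauchy–Schwarz give
$$\Pi_Kz=0,\qquad\|\vec z(t)\|_{\mathcal H^s}\le\|\zeta\|_{\mathcal H^s}+K^{-\alpha}\int_{t_0}^t[Z]_K\,dt'\le C. \tag{19}$$
In particular, $z$ does not blow up before it is stopped.

Put $h_2=-\mathbf 1_{\Omega'}\mathbf 1_{t_0\le t\le\tau}\Pi_KZ$, so that $\int\|h_2\|_{L^2}^2\le K^{2\alpha}$. Let $\widetilde{\mathbb P}$ be the Girsanov measure for $h_2$ alone. Let $U$ be the solution of (7) on $[t_0,T]$ with $\vec U(t_0)=X$, driven by the $\widetilde{\mathbb P}$-Brownian motion $W+\int_0^\cdot h_2$.

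On $\Omega'$, for $t_0\le t\le\tau$, the definition of $z$ gives
$$\Box(u_N-z)+\Pi_Nf(u_N-z;\sigma_N)=\Pi_N\xi-\Pi_KZ .$$
By pathwise uniqueness,
$$u_N=U+z\quad\text{on }[t_0,\tau],\text{ almost surely on }\Omega'. \tag{20}$$

Let $g(x)$ be the probability that the solution of (7) started from $D^{-1}x$ at time $t_0$ has $\mathcal R>A$. Then $\int ge^{-V_{t_0}}d\mu=\mathbf Q(\mathcal R>A)$. Since $\widetilde{\mathbb P}=\mathbb P$ on $\mathcal F_{t_0}$, the Markov property gives
$$\widetilde{\mathbb P}(\Omega'\cap\{\mathcal R(U)>A\})=\mathbb E[\mathbf 1_{\Omega'}\,g(DX)].$$
Combining (12), (18) and (13),
$$\mathbb P(\Omega'\cap\{\mathcal R(U)>A\})\le\exp\big(CK^{2\alpha}-cK^{2\alpha+\varepsilon}\big)\le CK^{-2\alpha}. \tag{21}$$

**Step 4: the comparison lasts until time $T$.** Work on $\Omega'\cap\{\mathcal R(U)\le A\}$. For $0\le j\le k$ we have $\|f^{(j)}(U;\sigma_N)\|_{\mathcal Y}\le CR_t(U)^{k-j}$. Hölder's inequality in time then gives
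$$\|f^{(j)}(U;\sigma_N)\|_{L^2(t_0,T;\mathcal Y)}\le CT^{1/2}A^{k-j}. \tag{22}$$
By (20) and (4), on $[t_0,\tau]$,
$$Z=\Pi_N\sum_{j=1}^k\frac1{j!}f^{(j)}(U;\sigma_N)z^j .$$
Lemma 3(b), (19) and (22) yield
$$\Big(\int_{t_0}^\tau[Z]_K^2\,dt\Big)^{1/2}\le CT^{1/2}\sum_{j=1}^kK^{(k-j)(\alpha+\varepsilon)+j\alpha-1+(k+2)\varepsilon}\le CT^{1/2}K^{\alpha-\varepsilon}.$$
The last step uses $k\alpha-1=\alpha-\delta$ and $(2k+2)\varepsilon\le\delta$. Since $K^\varepsilon\ge T^{k+1}$, the right side is strictly less than $K^\alpha T^{-1/2}$ for large $T$. Therefore $\tau=T$.

It follows that
$$\mathcal N_N=\Pi_N\sum_{j=0}^k\frac1{j!}f^{(j)}(U;\sigma_N)z^j\quad\text{on all of }[t_0,T].$$
By (3), Lemma 3(a), (19) and (22),
$$\sup_{t\le T}\|\vec v_N(t)\|_{\mathcal H^s}\le CTA^k\le K^k$$
for large $T$, because $\alpha+\varepsilon\le\frac58$ and $T\le K^{1/8}$. The part of $\Omega_N$ that we have excluded is controlled by (16) and (21). ∎

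## 5. Proofs of the main results

**Proof of Theorem 1.** Let $v$ be the maximal solution from Lemma 5. For $t_0\in(0,1]$ define
$$\Omega(t_0)=\{T^*>t_0,\ \|\mathcal N(v)\|_{L^2(0,t_0;H^{-\alpha})}<1\},$$
$$B_T=\Big\{\sup_{t<\min(T,T^*)}\|\vec v(t)\|_{\mathcal H^s}>T^{k\beta}\Big\}.$$
By Lemma 5, almost every point of $\Omega(t_0)\cap B_T$ lies in the event of Proposition 10 for all large $N$. Fatou's lemma gives
$$\mathbb P(\Omega(t_0)\cap B_T)\le CT^{-2\alpha\beta}\qquad(T\ge T_1).$$
By the Borel–Cantelli lemma, almost surely on $\Omega(t_0)$ only finitely many of the events $B_{2^n}$ occur.

If $T^*$ were finite, the blow-up alternative would force $B_{2^n}$ for all large $n$. So, almost surely on $\Omega(t_0)$, we have $T^*=\infty$ and
$$\sup_{t<2^n}\|\vec v(t)\|_{\mathcal H^s}\le2^{nk\beta}\quad\text{for all large }n.$$
This is the stated growth bound.

Finally, $\bigcup_{j\ge1}\Omega(1/j)$ has full probability by Lemma 5, and $\beta$ does not depend on $t_0$. ∎

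**Proof of Corollary 2.** On $\mathbb R^2$, define the Wick powers by mollifying in space with an even, compactly supported kernel. Fix $n\in\mathbb N$. On the torus $\mathbb R^2/(10n\mathbb Z)^2$, take the noise equal to $\xi$ on the fundamental square centred at $0$. Take a datum in $\mathcal H^s$ equal to $\vec u_0$ on $\{|x|<2n\}$.

By finite speed of propagation, the mollified stochastic convolutions on the plane and on the torus agree near the cone $\{|x|+t\le n\}$. Hence so do their variances and their Wick powers. Theorem 1 therefore gives, almost surely, a solution of (2) in this cone.

For uniqueness in the cone, use at time $t$ the restriction norms from the torus to the disc $\{|x|<n-t\}$. Lemma 3(a) holds in these norms with the same constant, by extending each factor. Inequality (3) holds in them too, by extending the data and the forcing and using finite speed of propagation. Gronwall's inequality then shows that any two solutions agree in the cone.

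The solutions for different $n$ thus agree where their cones overlap, and they define the unique global solution. ∎

## References

Statement numbers in [GKOT] and [RZ] refer to the arXiv versions.

[BG] N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020).

[B1] J. Bourgain, *Periodic nonlinear Schrödinger equation and invariant measures*, Comm. Math. Phys. 166 (1994).

[B2] J. Bourgain, *Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity*, Int. Math. Res. Not. (1998).

[DPD] G. Da Prato, A. Debussche, *Strong solutions to the stochastic quantization equations*, Ann. Probab. 31 (2003).

[FT] J. Forlano, L. Tolomeo, *On the unique ergodicity for a class of 2 dimensional stochastic wave equations*, arXiv:2102.09075.

[GKO] M. Gubinelli, H. Koch, T. Oh, *Renormalization of the two-dimensional stochastic nonlinear wave equations*, Trans. Amer. Math. Soc. 370 (2018), 7335–7359.

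[GKOT] M. Gubinelli, H. Koch, T. Oh, L. Tolomeo, *Global dynamics for the two-dimensional stochastic nonlinear wave equations*, Int. Math. Res. Not. (2022); arXiv:2005.10570.

[H] L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. 121 (1968).

[J] C. Jarzynski, *Nonequilibrium equality for free energy differences*, Phys. Rev. Lett. 78 (1997).

[MW] J.-C. Mourrat, H. Weber, *Global well-posedness of the dynamic $\Phi^4$ model in the plane*, Ann. Probab. 45 (2017).

[OQS] T. Oh, J. Quastel, P. Sosoe, *Global dynamics for the stochastic KdV equation with white noise as initial data*, arXiv:2308.04576.

[ORT] T. Oh, T. Robert, N. Tzvetkov, *Stochastic nonlinear wave dynamics on compact surfaces*, arXiv:1904.05277.

[OTWZ] T. Oh, L. Tolomeo, Y. Wang, G. Zheng, *Hyperbolic $P(\Phi)_2$-model on the plane*, arXiv:2211.03735.

[RZ] T. Robert, Y. Zine, *Stochastic complex Ginzburg-Landau equation on compact surfaces*, arXiv:2502.21128.

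[Ta] M. Talagrand, *Transportation cost for Gaussian and other product measures*, Geom. Funct. Anal. 6 (1996).

[To1] L. Tolomeo, *Global well posedness of the two-dimensional stochastic nonlinear wave equation on an unbounded domain*, Ann. Probab. 49 (2021), 1402–1426.

[To2] L. Tolomeo, *Ergodicity for the hyperbolic $P(\Phi)_2$-model*, preprint (2023).
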